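\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[headings]{fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{theorem*}{Theorem ($\mathrm{GL}(2)$ newforms)}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\p}{\mathfrak p}
\newcommand{\OF}{\mathfrak o}
\newcommand{\OO}{\mathfrak O}
\newcommand{\g}{\mathfrak g}
\newcommand{\Fl}{\mathcal F}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\PGL}{{\rm PGL}}
\newcommand{\PSL}{{\rm PSL}}
\newcommand{\GSp}{{\rm GSp}}
\newcommand{\PGSp}{{\rm PGSp}}
\newcommand{\K}{{\rm K}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Av}{{\rm Av}}
\newcommand{\vl}{{\rm vol}}

\begin{document}

\title{Local newforms for quasi-split groups}
\author{Claude}
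\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-split adjoint group over a non-archimedean local field. We construct a sequence of compact open subgroups of $G$, generalizing the groups $\Gamma_0(\p^n)$, such that every generic irreducible representation outside finitely many explicit Bernstein components has a one-dimensional space of fixed vectors at its minimal level. This level is the depth of the representation. We also prove that for the split groups of type ${\rm E}_6$, ${\rm E}_7$ and ${\rm E}_8$ no choice of subgroups has this multiplicity one property for all generic representations.
\end{abstract}
\maketitle

\section{Introduction}

Let $f \in S_k(\Gamma_0(M))$ be an eigenform for almost all Hecke operators. Atkin and Lehner \cite{AL} showed that among the cusp forms sharing almost all their eigenvalues with $f$, those of least level form a single line. The reason is local. Let $F$ be a non-archimedean local field with ring of integers $\OF$ and maximal ideal $\p$, and form Whittaker models with a character of $F$ of conductor $\OF$. The following result is due to Casselman \cite{C}.

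\begin{theorem*}
Let $(\pi,V)$ be a generic irreducible representation of $\PGL(2,F)$. Then $V$ contains non-zero vectors fixed by $\Gamma_0(\p^n)$ for some $n \geq 0$, and for the least such $n$ the fixed space is one-dimensional. If this $n$ is at least $2$, then the fixed space is spanned by a Whittaker function $W$ such that $t \mapsto W(\left[\begin{smallmatrix} t& \\ &1 \end{smallmatrix}\right])$ is the characteristic function of $\OF^\times$.
\end{theorem*}

Analogous theories exist for $\GL(n)$ \cite{JPSS}, \cite{AKY}, for $\PGSp(4)$ \cite{RS}, and for unramified odd unitary groups \cite{M}, \cite{AOY}. For ${\rm SO}(2n+1)$ there is a conjecture of Gross, studied in \cite{T}, \cite{Ch1} and \cite{Ch2}, and $\SL(2)$ is treated in \cite{LR}. In each case the subgroups are designed for one family of classical groups. We know of no published construction for $\PGSp(2n)$ with $n \geq 3$, for an exceptional group, or for groups in general.

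This paper addresses the general problem. Let $G$ be a quasi-split adjoint group over $F$. We say that a sequence $K_0,K_1,\dots$ of compact open subgroups of $G$ is a \emph{newform sequence} for a set of irreducible representations if, for each $(\pi,V)$ in the set, the spaces $V^{K_n}$ are not all zero and the first non-zero one has dimension one. The question is whether every $G$ has a newform sequence for its generic representations. We show that the answer is no, and that it becomes yes when finitely many Bernstein components are removed.

Let $T$ be a maximal torus in a Borel subgroup of $G$, and let $\rho^\vee:F^\times \to T$ be half the sum of the positive coroots. We call an irreducible representation \emph{nearly unramified} if it is a subquotient of a principal series representation induced from a depth zero character $\chi$ of $T$ such that $\chi \circ \rho^\vee$ is unramified. These representations make up finitely many Bernstein components. For a rational number $r \geq 0$ we define a compact open subgroup $\K(r)$ in \eqref{Kdefeq}, and we write $V(r)$ for the space of $\K(r)$ fixed vectors in a representation $(\pi,V)$. If $G=\PGL(2,F)$, then $\K(r)=\Gamma_0(\p^{\lfloor 2r \rfloor+2})$, and the nearly unramified representations are those with a non-zero $\Gamma_0(\p)$ fixed vector. Further notation is fixed in section \ref{notationsec}. The two parts of the following theorem are proved in sections \ref{qssec} and \ref{esec}.

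\begin{maintheorem}
Let $G$ be a quasi-split adjoint group over a non-archimedean local field $F$.
\begin{enumerate}
\item[i)] Let $(\pi,V)$ be a generic irreducible representation of $G$ of depth $d$. Then $V(r) \neq 0$ if and only if $r \geq d$. If $\pi$ is not nearly unramified, then
$$
\dim V(d)=1,
$$
and $V(d)$ is spanned by a Whittaker function whose restriction to $T$ is the characteristic function of $\rho^\vee(\OF^\times)T_{0+}$. In particular, $G$ has a newform sequence for the generic representations that are not nearly unramified.
\item[ii)] Assume that $G$ is split of type ${\rm E}_6$, ${\rm E}_7$ or ${\rm E}_8$. There exist generic, tempered, irreducible representations $(\pi,V)$ of $G$ such that $\dim V^K \neq 1$ for every compact open subgroup $K$ of $G$. In particular, $G$ has no newform sequence for the set of all its generic representations.
\end{enumerate}
\end{maintheorem}

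There is no hypothesis on the characteristic or residual characteristic of $F$, or on the splitting field of $G$. Part i) applies, for example, to representations of $\GSp(2n,F)$ with trivial central character, which is the local setting for Siegel modular forms of degree $n$. Our level is the depth and not the exponent of an $\varepsilon$-factor, and in rank greater than one our groups differ from those of \cite{JPSS} and \cite{RS}. For groups other than those in ii), we do not decide whether some other sequence also covers the nearly unramified representations.

Multiplicity one was previously known in general for vectors that transform under a compact open subgroup by a non-trivial character approximating the Whittaker character. This idea goes back to Rodier \cite{R2}. Its sharp form in terms of the depth is due to Yang \cite{Y} in a categorical setting, and to Ohara and Tsai \cite{OT} for tamely ramified $p$-adic groups. The proof of i) uses this result, which is Lemma \ref{whittakerlemma} below. The group $\K(r)$ is built so that its fixed vectors have a Fourier expansion indexed by a finite local ring. The units contribute one copy of the space in Lemma \ref{whittakerlemma}, and for $r>0$ the non-units contribute only when the depth is less than $r$. The proof of ii) is independent of i), and is an analysis of the orbits of $K$ on the flag variety.

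Part ii) shows that some representations must be excluded from i). The groups in i) are also close to being as large as possible. Let $q$ be the order of $\OF/\p$. If $K$ is any compact open subgroup with a non-zero fixed vector in every generic tempered irreducible representation of depth at most $r$, then $\vl(\K(r)) \geq (1-q^{-1})\vl(K)$. This is included in Theorem \ref{qstheorem}.

\section{Notation and preliminaries}
\label{notationsec}

Throughout, $F$ is a non-archimedean local field whose residue field $k=\OF/\p$ has order $q$ and characteristic $p$. The valuation $\ord$ is normalized by $\ord(F^\times)=\Z$ and is extended to finite extensions of $F$. We fix a character $\psi$ of $F$ that is trivial on $\OF$ and non-trivial on $\p^{-1}$. Algebraic groups are identified with their groups of $F$-points, and representations are smooth and complex.

Let $G \neq 1$ be a connected, quasi-split, semisimple group of adjoint type over $F$. Let $S$ be a maximal split torus, $T$ its centralizer, $B=TN$ a Borel subgroup, and $TN^-$ the opposite Borel subgroup. Let $\Delta$ be the set of simple roots of $S$. For $\alpha \in \Delta$ let $F_\alpha$ be the field of definition of an absolute root restricting to $\alpha$, and set
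$$
L=\prod_{\alpha \in \Delta}F_\alpha .
$$
Since $G$ is adjoint, the simple roots identify $T$ with $L^\times$, and $\rho^\vee$ becomes the inclusion $F^\times \subset L^\times$. The simple root coordinates define a surjective homomorphism $\lambda:N \to L$ with $\lambda(tnt^{-1})=t\lambda(n)$ for $t \in T$. Let $\tr:L \to F$ be the trace, and put $\psi_N(n)=\psi(\tr\,\lambda(n))$. Every non-degenerate character of $N$ is conjugate under $T$ to $\psi_N$. For a representation $(\pi,V)$ of $G$, let $V_{N,\psi}$ be the largest quotient of $V$ on which $N$ acts by $\psi_N$. If $\pi$ is irreducible, then $\dim V_{N,\psi} \leq 1$ by \cite{S}, and $\pi$ is \emph{generic} if this dimension is one. In that case we fix a non-zero linear form $\Lambda$ on $V_{N,\psi}$. The Whittaker function of $v \in V$ is $g \mapsto \Lambda(\pi(g)v)$.

For $t \in \R$ let $L_t$ (respectively $L_{t+}$) be the set of $z \in L$ all of whose coordinates have valuation $\geq t$ (respectively $>t$). For an $\OF$-lattice $\mathfrak a \subset L$ let $\mathfrak a^\vee=\{z \in L: \tr(z\mathfrak a) \subset \OF\}$. This is the annihilator of $\mathfrak a$ for the pairing $\psi(\tr(zz'))$.

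Let $\mathcal B$ be the Bruhat--Tits building of $G$, and let $\mathcal A$ be the apartment of $S$. For $y \in \mathcal B$ and $t \geq 0$, the Moy--Prasad groups $G_{y,t}$ and $G_{y,t+}$ are normal subgroups of the parahoric group $G_{y,0}$; see \cite{MP1} and \cite{MP2}. Let $y \in \mathcal A$. We write $N_{y,t}$ (respectively $N_{y,t+}$) for the group generated by the affine root groups $U_a$ such that $a$ has positive gradient and $a(y) \geq t$ (respectively $a(y)>t$), and similarly for $N^-$. We have $T_0=L_0^\times$ and $T_{t+}=1+L_{t+}$, and $T_t=1+L_t$ for $t>0$. There are Iwahori factorizations
\begin{equation}
\label{iwahorieq}
G_{y,t+}=N_{y,t+}T_{t+}N^-_{y,t+} \quad (t \geq 0), \qquad G_{y,t}=N_{y,t}T_tN^-_{y,t} \quad (t>0),
\end{equation}
in which the factors are the intersections with $N$, $T$ and $N^-$. The stabilizer of $y$ in $N$ is $N_{y,0}$, and each $N$-orbit in $\mathcal B$ meets $\mathcal A$ exactly once.

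For $\alpha \in \Delta$, the images under $\lambda$ of the groups $U_a$ with gradient $\alpha$ are the fractional ideals of $F_\alpha$, and adding $c \in \ord(F_\alpha^\times)$ to $a$ raises the valuation of the ideal by $c$. Let $a_\alpha$ be the affine root with gradient $\alpha$ whose ideal is the smallest one strictly containing the inverse different of $F_\alpha/F$. We identify $\mathcal A$ with $X_*(S) \otimes \R$ by taking as origin the common zero of the $a_\alpha$. Thus $\alpha$ is itself an affine root, and $\psi_N$ is non-trivial on the corresponding affine root group. Since $\alpha(\rho^\vee)=1$ for $\alpha \in \Delta$, we obtain
\begin{equation}
\label{imageeq}
\lambda(N_{r\rho^\vee,t})=(L_{(r-t)+})^\vee, \qquad \lambda(N_{r\rho^\vee,t+})=(L_{r-t})^\vee \qquad (r,t \geq 0).
\end{equation}

The \emph{depth} of an irreducible representation $(\pi,V)$ is the least $d \geq 0$ such that $V^{G_{y,d+}} \neq 0$ for some $y \in \mathcal B$. By \cite{MP1}, the depths are rational numbers with a common denominator depending only on $G$.

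For groups that split over a tamely ramified extension, the next lemma is Proposition 2.2.2 of \cite{OT}, which adapts Theorem 6.3 of \cite{Y}. We include a proof because we do not assume tameness.

\begin{lemma}
\label{whittakerlemma}
Let $r \geq 0$ be rational, and let $(\pi,V)$ be an irreducible representation of $G$ of depth at most $r$. For $y \in \mathcal A$ define
$$
M_y=\{v \in V^{G_{y,r+}}: \pi(n)v=\psi_N(n)v \text{ for } n \in N_{y,0}\}.
$$
If $x=r\rho^\vee$, then the natural map $M_x \to V_{N,\psi}$ is an isomorphism.
\end{lemma}

\begin{proof}
Choose a positive integer $m$ with $mr \in \Z$, and let $\Psi$ be the set of functions $a+j/m$, where $a$ is an affine root and $j \in \Z$. The zero sets of these functions define a $G$-invariant subdivision of $\mathcal B$ into open cells $\sigma$, on each of which $G_{y,r+}$ is a constant group $G_{\sigma,r+}$. The Schneider--Stuhler complex, that is, the cellular chain complex of $\mathcal B$ with coefficients $\sigma \mapsto V^{G_{\sigma,r+}}$, is a resolution of $V$. This is proved in \cite{BS}, extending \cite{SS}.

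Apply the exact functor $(\cdot)_{N,\psi}$. The cells of $\mathcal A$ represent the $N$-orbits of cells, and the stabilizer in $N$ of the cell $\sigma$ through $y \in \mathcal A$ is the compact group $N_{y,0}$, which fixes $\sigma$ pointwise. We therefore obtain a resolution $\mathcal M$ of $V_{N,\psi}$ with terms
$$
\mathcal M_i=\bigoplus_{\sigma \subset \mathcal A,\ \dim \sigma=i}M_\sigma,
$$
where $M_\sigma=M_y$ for $y \in \sigma$. If $\tau$ is a face of $\sigma$ of codimension one and $y' \in \tau$, then the component $M_\sigma \to M_\tau$ of the differential is, up to the orientation sign, the projection onto the $\psi_N$-eigenspace of $N_{y',0}$.

If $\alpha(y)>r$ for some $\alpha \in \Delta$, then $\psi_N$ is non-trivial on $N_{y,r+}$, so $M_y=0$. Hence only cells in the cone
$$
\mathcal C=\{y \in \mathcal A: \alpha(y) \leq r \text{ for all } \alpha \in \Delta\}
$$
contribute. This cone is a subcomplex with apex $x$. For $y \in \mathcal C$, let $\Psi(y)$ be the set of $a \in \Psi$ with positive gradient and $a(y) \geq 0$. This is a subset of $\Psi(x)$ whose complement has finite cardinality $h(y)$, and $h(y)=0$ only for $y=x$. Partition $\mathcal C$ into strata according to the value of $\Psi(y)$. Each stratum is a finite union of cells.

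For $y \in \mathcal C$ the character $\psi_N$ is trivial on $N_{y,r+}$. By \eqref{iwahorieq}, $M_y$ is then the space of vectors that are fixed by $T_{r+}N^-_{y,r+}$ and transform by $\psi_N$ under $N_{y,0}$. The set $\Psi(y)$ determines $N_{y,0}$. It also determines $N^-_{y,r+}$, because an affine root $a$ with negative gradient satisfies $a(y)>r$ exactly when $r-a \notin \Psi(y)$. Thus $M_y$ is a constant space $M_R$ on each stratum $R$, and the above projections between cells of $R$ are the identity.

If $y'$ lies in the closure of the cell through $y$, then $\Psi(y') \supset \Psi(y)$. So the cells with $h \leq j$ define an exhaustive increasing filtration of $\mathcal M$ by subcomplexes, and the term $j=0$ is $M_x$. For $j>0$ the graded piece is the direct sum, over the strata $R$ with $h=j$, of the complexes computing the Borel--Moore homology of $R$ with constant coefficients $M_R$. It remains to see that this homology vanishes for $R \neq \{x\}$.

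Such a stratum is defined inside $\mathcal C$ by inequalities $b_\beta \leq \beta(y)<c_\beta$, one pair for each positive root $\beta$, and $c_\alpha \leq r$ for some $\alpha \in \Delta$. Let $\omega$ be the fundamental coweight dual to $\alpha$. The condition $\alpha(y) \leq r$ is redundant, the other conditions defining $\mathcal C$ are invariant under translation by $\R\omega$, and $\beta(\omega) \geq 0$ for all positive $\beta$. Hence the non-empty fibers of $R \to \mathcal A/\R\omega$ are half-open intervals. These have no compactly supported cohomology, so by the Leray spectral sequence neither does $R$. By duality, the Borel--Moore homology of $R$ is zero.
\end{proof}

\section{Newforms in quasi-split groups}
\label{qssec}

Let $r \geq 0$ be rational and put $x=r\rho^\vee$. For an $\OF$-lattice $\mathfrak a$ with $L_{r+} \subset \mathfrak a \subset L_0$ define
$$
J(\mathfrak a)=\{n \in N_{x,0}: \lambda(n) \in \mathfrak a^\vee\}\cdot G_{x,r+}.
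$$
This is a compact open subgroup of $G$, since $G_{x,r+}$ is normal in $G_{x,0}$. Let
$$
\OO=\OF+L_{0+},
$$
where $\OF$ is embedded diagonally in $L$. Then $\OO$ is a local ring with maximal ideal $L_{0+}$ and residue field $k$. Its group of units is the subgroup $\OO^\times=\rho^\vee(\OF^\times)T_{0+}$ of $T_0$, and it normalizes $J(\OO)$ and $J(L_{0+})$. We define
\begin{equation}
\label{Kdefeq}
\K(r)=\OO^\times J(\OO), \qquad \K'(r)=\OO^\times J(L_{0+}).
\end{equation}
By \eqref{iwahorieq} we have $T \cap J(\mathfrak a)=T_{r+}$, so by \eqref{imageeq} the group $\K(r)$ has index $[\OO:L_{0+}]=q$ in $\K'(r)$. For a representation $(\pi,V)$ we write $V(r)$ and $V'(r)$ for the vectors fixed by $\K(r)$ and $\K'(r)$, respectively.

For split $G$ these groups have the following description. Let $u_\beta:F \to G$ be the root homomorphisms of a Chevalley system compatible with $\lambda$, let ${\rm ht}(\beta)$ be the height of a positive root $\beta$, and let $s=r+1$. Then $\K(r)$ is generated by $\rho^\vee(\OF^\times)T_{0+}$, by the elements
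$$
\prod_{\alpha \in \Delta}u_\alpha(b_\alpha) \qquad \text{with } b_\alpha \in \p^{-1} \text{ and } \sum_{\alpha \in \Delta}b_\alpha \in \OF,
$$
and by the groups
$$
u_\beta(\p^{-\lfloor {\rm ht}(\beta)s \rfloor}) \quad ({\rm ht}(\beta) \geq 2), \qquad
u_{-\beta}(\p^{\lfloor ({\rm ht}(\beta)+1)s \rfloor}) \quad ({\rm ht}(\beta) \geq 1).
$$
For $\PGL(2,F)$ this is $\Gamma_0(\p^n)$ with $n=\lfloor 2r \rfloor+2$, and $\K'(r)$ is conjugate to $\Gamma_0(\p^{n-1})$.

\begin{lemma}
\label{fourierlemma}
Let $(\pi,V)$ be an irreducible representation of $G$, let $r \geq 0$ be rational, and define $M_x$ by the formula in Lemma \ref{whittakerlemma}. For $v \in M_x$ put
$$
\Av(v)=\sum_{u \in \OO^\times/T_{r+}}\pi(u)v.
$$
Then $\Av$ is injective, and
\begin{equation}
\label{decompeq}
V(r)=V'(r) \oplus \Av(M_x).
\end{equation}
Moreover, if $\pi$ is generic and $t \in T$, then $\Lambda(\pi(t)\Av(v))$ equals $\Lambda(v)$ for $t \in \OO^\times$ and is zero otherwise.
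\end{lemma}

\begin{proof}
Let $J=N_{x,0}G_{x,r+}$. By \eqref{imageeq} we have $\lambda(N_{x,0})=(L_{r+})^\vee$ and $\lambda(N_{x,r+})=(L_0)^\vee$. Since $N \cap G_{x,r+}=N_{x,r+}$, the rule $ng \mapsto \lambda(n)$ defines a surjective homomorphism
$$
J \longrightarrow (L_{r+})^\vee/(L_0)^\vee,
$$
and $J(\mathfrak a)$ is the inverse image of $\mathfrak a^\vee/(L_0)^\vee$. The characters of $J$ that factor through this homomorphism are
$$
\theta_z(ng)=\psi(\tr(z\lambda(n))), \qquad z \in L_0/L_{r+},
$$
and $\theta_z$ is trivial on $J(\mathfrak a)$ if and only if $z \in \mathfrak a$. Let $V_z$ be the $\theta_z$-eigenspace of $J$ in $V$. Then $V_1=M_x$, and $\pi(u)V_z=V_{u^{-1}z}$ for $u \in T_0$. Since $\OO$ is the disjoint union of $L_{0+}$ and $\OO^\times$, we get
$$
V^{J(\OO)}=\bigoplus_{z \in \OO/L_{r+}}V_z=V^{J(L_{0+})} \oplus \bigoplus_{u \in \OO^\times/T_{r+}}\pi(u)V_1.
$$
The group $\OO^\times$ preserves $V^{J(L_{0+})}$ and permutes the remaining summands transitively, while $T_{r+} \subset G_{x,r+}$ acts trivially on $V_1$. Hence $\Av$ is injective, and taking $\OO^\times$-invariants gives \eqref{decompeq}.

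Assume that $\pi$ is generic. For $v \in M_x$, $t \in T$ and $n \in N_{x,0}$ we have
$$
\psi(\tr\,\lambda(n))\Lambda(\pi(t)v)=\Lambda(\pi(tn)v)=\psi(\tr(t\lambda(n)))\Lambda(\pi(t)v).
$$
As $\lambda(n)$ runs through $(L_{r+})^\vee$, this shows that $\Lambda(\pi(t)v)=0$ unless $t \in 1+L_{r+}=T_{r+}$. For $t \in T_{r+}$ we have $\pi(t)v=v$. Replacing $t$ by $tu$ and summing over $u$ proves the last assertion.
\end{proof}

\begin{lemma}
\label{oldlemma}
Let $(\pi,V)$ be an irreducible representation of $G$, let $r \geq 0$ be rational, and assume that $V'(r) \neq 0$. If $r>0$, then the depth of $\pi$ is less than $r$. If $r=0$, then $\pi$ is nearly unramified.
\end{lemma}

\begin{proof}
By \eqref{imageeq} we have $\lambda(N_{x,r})=(L_{0+})^\vee$, so $\K'(r)$ contains $N_{x,r}$. It also contains $T_{0+}$ and $N^-_{x,r+}$. Let $y=x+\epsilon\rho^\vee$ with $\epsilon>0$ small. Then
$$
N_{y,r}=N_{y,r+}=N_{x,r}, \qquad N^-_{y,r}=N^-_{y,r+}=N^-_{x,r+}.
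$$
Assume that $r>0$. Then $T_r \subset T_{0+}$, so $G_{y,r} \subset \K'(r)$ by \eqref{iwahorieq}. Since $G_{y,r}=G_{y,r'+}$ for some $r'$ with $0 \leq r'<r$, the depth of $\pi$ is less than $r$.

Assume that $r=0$. Then $y$ lies in an open alcove, and $\K'(0)=\OO^\times G_{y,0+}$. By Proposition 6.7 of \cite{MP2}, the projection to the Jacquet module $V_N$ is injective on $V^{G_{y,0+}}$. Thus the finite-dimensional $T$-module $V_N$ has a non-zero $\OO^\times$ fixed vector, and so it has a quotient character that is trivial on $\OO^\times=\rho^\vee(\OF^\times)T_{0+}$. By Frobenius reciprocity, $\pi$ is nearly unramified.
\end{proof}

\begin{theorem}
\label{qstheorem}
Let $G$ be a quasi-split adjoint group over $F$, let $r \geq 0$ be rational, and let $(\pi,V)$ be an irreducible representation of $G$ of depth $d$.
\begin{enumerate}
\item[i)] We have $V(r)=0$ if $r<d$, and in all cases
\begin{equation}
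\label{dimeq}
\dim V(r)-\dim V'(r)=\begin{cases} 1 & \text{if $\pi$ is generic and $r \geq d$,} \\ 0 & \text{otherwise.} \end{cases}
\end{equation}
\item[ii)] If $\pi$ is generic and not nearly unramified, then $V(d)$ is one-dimensional. It is spanned by a vector whose Whittaker function restricts on $T$ to the characteristic function of $\rho^\vee(\OF^\times)T_{0+}$.
\item[iii)] If a compact open subgroup $K$ has a non-zero fixed vector in every generic tempered irreducible representation of depth at most $r$, then $\vl(\K(r)) \geq (1-q^{-1})\vl(K)$.
\end{enumerate}
\end{theorem}

\begin{proof}
i) If $r<d$, then $V'(r) \subset V(r) \subset V^{G_{x,r+}}=0$. If $r \geq d$, then Lemma \ref{fourierlemma} and Lemma \ref{whittakerlemma} give $\dim V(r)-\dim V'(r)=\dim M_x=\dim V_{N,\psi}$.

ii) Take $r=d$. By Lemma \ref{oldlemma} we have $V'(d)=0$, so $V(d)=\Av(M_x)$. By Lemma \ref{whittakerlemma}, $M_x$ is spanned by a vector $v$ with $\Lambda(v)=1$. The last assertion of Lemma \ref{fourierlemma} shows that $\Av(v)$ is the required vector.

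iii) Let $\mu$ be the Plancherel measure, so that $\vl(H)^{-1}=\int \dim \sigma^H\, d\mu(\sigma)$ for every compact open subgroup $H$. Let $\Sigma$ be the set of generic tempered irreducible representations of depth at most $r$. By \eqref{dimeq},
$$
\vl(K)^{-1} \geq \mu(\Sigma)=\vl(\K(r))^{-1}-\vl(\K'(r))^{-1}=(1-q^{-1})\vl(\K(r))^{-1}. \qedhere
$$
\end{proof}

If $m$ is a common denominator for the depths, then the groups $\K(n/m)$ for $n=0,1,2,\dots$ form the newform sequence required in i) of the Main Theorem.

\section{Newforms in type E}
\label{esec}

We first prove two lemmas about $\PGL(5)$. For $R=F$, $\OF$ or $\OF/\p^j$, let $\Fl(R)$ be the set of complete flags of direct summands of $R^5$, so that $\Fl(F)=\Fl(\OF)$. Let $Q=\PSL(5,k)$, and let $U \subset Q$ be the upper triangular unipotent subgroup. Let $\g$ be the space of $5 \times 5$ matrices over $k$ modulo scalars, with matrix units $e_{ab}$. For $j \geq 1$ let $\Gamma(j)$ be the kernel of $\PGL(5,\OF) \to \PGL(5,\OF/\p^j)$. A generator of $\p$ identifies $\Gamma(j)/\Gamma(j+1)$ with $\g$. For a subgroup $H$ of $\PGL(5,\OF)$, we let $\bar H$ be its image in $\PGL(5,k)$, and we let $\g_j(H) \subset \g$ be the image of $H \cap \Gamma(j)$.

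\begin{lemma}
\label{flaglemma}
Let $H$ be a compact open subgroup of $\PGL(5,F)$ that is transitive on $\Fl(F)$. After replacing $H$ by a conjugate, we have $H \subset \PGL(5,\OF)$, $\bar H \supset Q$, and $\g_1(H) \neq 0$.
\end{lemma}

\begin{proof}
The group $H$ stabilizes a simplex in the building of $\PGL(5,F)$, and it acts by translations on the set $\Z/5\Z$ of types of vertices. Since $5$ is prime, $H$ fixes a vertex or stabilizes a chamber. The stabilizer of a chamber contains an Iwahori subgroup with index $5$, and so has at least $120/5$ orbits on $\Fl(F)$. We may therefore assume that $H \subset \PGL(5,\OF)$. Then $\bar H$ is transitive on $\Fl(k)$. By a theorem of Higman \cite{H}, a group of collineations of $\mathbb P^n(k)$, $n \geq 2$, that is transitive on complete flags contains $\PSL(n+1,k)$, except possibly when $(n,q)$ is $(2,2)$, $(2,8)$ or $(3,2)$. Hence $\bar H \supset Q$.

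Suppose that $\g_1(H)=0$. Then the transitive action of $H$ on $\Fl(\OF/\p^2)$ factors through $\bar H$. Let $Z_1 \subset \dots \subset Z_4$ be the standard flag in $k^5$, and let $\Omega$ be the set of its $q^{10}$ lifts to $\Fl(\OF/\p^2)$. The stabilizer of the standard flag in $\bar H$ is transitive on $\Omega$, and contains $U$ as a normal subgroup of index prime to $p$. The number of $U$-orbits on $\Omega$ divides both this index and $q^{10}$, so $U$ is transitive. Since $|U|=q^{10}$, the group $U$ acts freely on $\Omega$.

For $1 \leq i \leq 4$ let $\Omega_i$ be the set of lifts of $Z_i$ to a direct summand of $(\OF/\p^2)^5$. This is an affine space under $\Hom(Z_i,k^5/Z_i)$. The stabilizer of $Z_i$ in $Q$ acts on it by affine maps, with the natural linear part. The unipotent radical $U_i \cong \Hom(k^5/Z_i,Z_i)$ of this stabilizer thus acts by translations, through an additive map
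$$
\phi_i:\Hom(k^5/Z_i,Z_i) \longrightarrow \Hom(Z_i,k^5/Z_i)
$$
that commutes with $\SL(i,k) \times \SL(5-i,k)$. One of these two factors is $\SL(c,k)$ with $c \geq 3$. Under this factor, one side is a direct sum of copies of $k^c$, and the other is a direct sum of copies of its dual. Because $c \geq 3$, the stabilizer of a non-zero vector in either of these two modules fixes no non-zero vector in the other. So $\phi_i$ vanishes on each summand of its source, and $U_i$ acts trivially on $\Omega_i$. The element $1+e_{15}$ lies in every $U_i$, and hence acts trivially on $\Omega$. This is a contradiction.
\end{proof}

\begin{lemma}
\label{productlemma}
Let $C$ be a compact open subgroup of $\PGL(2,F) \times \PGL(5,F)$ that is transitive on $\mathbb P^1(F)$ and on $\Fl(F)$. Then $C$ is transitive on $\mathbb P^1(F) \times \Fl(F)$.
\end{lemma}

\begin{proof}
Let $H$ be the image of $C$ in $\PGL(5,F)$; we may assume that it satisfies the conclusions of Lemma \ref{flaglemma}. Let $D=\{h \in H:(1,h) \in C\}$, an open normal subgroup of $H$. It suffices to show that $D$ is transitive on $\Fl(F)$.

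The finite group $H/D$ is a continuous quotient of the image of $C$ in $\PGL(2,F)$. This image stabilizes a vertex or an edge of the tree, so every prime divisor of $|H/D|$ divides $q(q^2-1)$. By Zsigmondy's theorem there is a prime that divides $q^5-1$ but no $q^i-1$ with $1 \leq i<5$. This prime divides $|Q|$ but not $|H/D|$. Since $Q$ is simple, it follows that $\bar D \supset Q$. In particular, each $\g_j(D)$ is stable under $Q$.

We claim that a non-zero $Q$-stable additive subgroup $\mathfrak m$ of $\g$ contains $ke_{ab}$ for all $a \neq b$. As $U$ is a $p$-group, it fixes a non-zero element of $\mathfrak m$; let $z$ be a matrix representing it. For $u=1+e_{ab}$ with $a<b$, the matrix $uzu^{-1}-z$ is scalar and has rank at most $2$, so it is zero. Thus $z$ commutes with all such $e_{ab}$, and its class is a non-zero multiple of $e_{15}$. The claim follows because $Q$ is transitive on the nilpotent matrices of rank one.

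By the claim, $e_{23} \in \g_1(H)$. Since $[D,H \cap \Gamma(1)] \subset D \cap \Gamma(1)$ and $1+e_{12} \in \bar D$, we get $e_{13} \in \g_1(D)$, and hence $e_{12} \in \g_1(D)$. If $\g_j(D) \neq 0$, then $e_{23} \in \g_j(D)$, and a commutator gives $e_{13}=[e_{12},e_{23}] \in \g_{j+1}(D)$. By induction, every $\g_j(D)$ contains $ke_{ab}$ for all $a \neq b$. Therefore $D \cap \Gamma(j)$ is transitive on the fiber of $\Fl(\OF/\p^{j+1}) \to \Fl(\OF/\p^j)$ over the standard flag. As $\bar D$ is transitive on $\Fl(k)$, the group $D$ is transitive on $\Fl(\OF/\p^j)$ for all $j$. Since $D$ is open, it is transitive on $\Fl(\OF)$.
\end{proof}

From now on $G$ is split and adjoint of type ${\rm E}_6$, ${\rm E}_7$ or ${\rm E}_8$. We number the simple roots as in Bourbaki, so that the Dynkin diagram is the chain $1,3,4,5,6,\dots$ together with the node $2$ joined to $4$. For a set $I$ of nodes, let $P_I \supset B$ be the parabolic subgroup whose Levi factor has simple roots $I$, and write $P_i=P_{\{i\}}$. Given a compact open subgroup $K$ of $G$, we set
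$$
X=K \backslash G/B, \qquad d_i=|X|-|K \backslash G/P_i|.
$$
An unramified character of a Levi subgroup is trivial on all compact subgroups. So, by Mackey's formula, the dimension of the space of $K$ fixed vectors in a parabolically induced representation is unchanged when the inducing representation is twisted by an unramified character. We will use this for $G$ and for $\PGL(3,F)$.

\begin{lemma}
\label{edgelemma}
Let $K$ be a compact open subgroup of $G$, and assume that $d_i=1$ for some node $i$. Then $|X|=2$, and $K$ is transitive on $G/P_j$ for every node $j$.
\end{lemma}

\begin{proof}
For each node $i$ let $\sim_i$ be the equivalence relation on $X$ whose classes are the fibers of $X \to K \backslash G/P_i$. Since $P_I$ is generated by the $P_i$ with $i \in I$, the fibers of $X \to K \backslash G/P_I$ are the classes of the equivalence relation generated by the $\sim_i$ with $i \in I$.

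Let $i$ and $j$ be adjacent, let $P=P_{\{i,j\}}$, and let $Y \subset X$ be the fiber over $KgP$. We claim that
\begin{equation}
\label{planeeq}
|Y/{\sim_i}|=|Y/{\sim_j}|.
\end{equation}
The group $g^{-1}Kg \cap P$ acts on $P/B$ through a compact open subgroup of $\PGL(3,F)$, and the two sides count its orbits on the points and on the lines of $\mathbb P^2(F)$. By the remark before the lemma, they are the dimensions of its fixed spaces in the normalized induced representations $1_{\GL(1)} \times 1_{\GL(2)}$ and $1_{\GL(2)} \times 1_{\GL(1)}$. These representations have the same composition factors by Theorem 1.9 of \cite{Z}, which proves \eqref{planeeq}.

Summing over $Y$ gives $d_i=d_j$. As the diagram is connected and simply laced, $d_i=1$ for all $i$. Thus $\sim_i$ has one class $X_i$ with two elements, and its other classes are single points. We have the following two rules for distinct nodes $i$ and $j$.
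\begin{enumerate}
\item[a)] If $i$ and $j$ are adjacent, then $X_i$ meets $X_j$.
\item[b)] If $i$ and $j$ are not adjacent and $X_i$ meets $X_j$, then $X_i=X_j$.
\end{enumerate}
If a) were false, then $Y=X_i$ would be a fiber violating \eqref{planeeq}. For b), note that $P_iP_j=P_jP_i$, so the relations $\sim_i$ and $\sim_j$ commute. Suppose that $X_i=\{a,b\}$ and $X_j=\{b,c\}$ with $a \neq c$. From $a \sim_i b \sim_j c$ we obtain $b'$ with $a \sim_j b' \sim_i c$. Since $a \notin X_j$ and $c \notin X_i$, this gives $a=b'=c$, a contradiction.

By a), each of $X_2$, $X_3$ and $X_5$ meets the two-element set $X_4$. So two of them meet, and these two are equal by b). If $X_3=X_j$ with $j=2$ or $5$, then $X_1$ meets $X_j$ by a), and so $X_1=X_j=X_3$ by b). If $X_2=X_5$, then in the same way $X_6=X_2=X_5$. In every case there is a connected set $I$ of at least two nodes on which $i \mapsto X_i$ is constant.

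Suppose that $l \notin I$ is adjacent to $i \in I$, and choose $j \in I$ different from $i$. The diagram is a tree, so $l$ is not adjacent to $j$. By a), $X_l$ meets $X_i=X_j$, and by b), $X_l=X_j$. We may thus enlarge $I$ until it contains every node, and all the $X_i$ are equal. Since the $P_i$ generate $G$, the relations $\sim_i$ together have only one class. Hence $X=X_i$ for every $i$.
\end{proof}

\begin{theorem}
\label{etheorem}
Let $G$ be a split adjoint group over $F$ of type ${\rm E}_6$, ${\rm E}_7$ or ${\rm E}_8$. Let $i$ be a node, let $M$ be the standard Levi factor of $P_i$, and let ${\rm St}_M$ be the Steinberg representation of $M$. For an unramified character $\xi$ of $M$, let $(\pi_\xi,V_\xi)$ be the representation of $G$ obtained from $\xi \otimes {\rm St}_M$ by normalized induction. Then
$$
\dim V_\xi^K \neq 1
$$
for every compact open subgroup $K$ of $G$. Moreover, for unitary $\xi$ in general position, $\pi_\xi$ is irreducible, tempered and generic.
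\end{theorem}

\begin{proof}
The Steinberg representation of $M$ is $C^\infty(P_i/B)$ modulo the constants, so its unnormalized induction to $G$ is $C^\infty(G/B)/C^\infty(G/P_i)$. Since unramified twists do not affect the dimension, we have $\dim V_\xi^K=d_i$.

Suppose that $d_i=1$. By Lemma \ref{edgelemma}, $K$ has two orbits on $G/B$ and is transitive on every $G/P_j$. Let $I=\{1,2,4,5,6\}$. This set has type ${\rm A}_1 \times {\rm A}_4$, the first factor being the node $1$. As $G$ is adjoint, the center of the Levi factor of $P_I$ is a split torus. So there is an open surjective homomorphism
$$
P_I \longrightarrow \PGL(2,F) \times \PGL(5,F),
$$
and it identifies $P_I/B$ with $\mathbb P^1(F) \times \Fl(F)$. Let $C$ be the image of $K \cap P_I$. The transitivity of $K$ on $G/P_1$ implies that $C$ is transitive on $P_I/P_1=\Fl(F)$. Likewise $C$ is transitive on $P_I/P_2$, which maps onto $\mathbb P^1(F)$. By Lemma \ref{productlemma}, $C$ is transitive on $P_I/B$. Since $K$ is transitive on $G/P_I$, it is transitive on $G/B$. This contradicts $|X|=2$.

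For the last assertion, $\pi_\xi$ is tempered when $\xi$ is unitary, because ${\rm St}_M$ is square-integrable modulo the center. It has a non-zero Whittaker functional by Rodier's heredity theorem \cite{R1}, because ${\rm St}_M$ is generic. Finally, $\pi_\xi$ is irreducible for $\xi$ in a non-empty Zariski open set of unramified characters by Th\'eor\`eme VI.8.5 of \cite{Re}, and the unitary characters are Zariski dense.
\end{proof}

\end{document}
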